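\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theorembodyfont{\normalfont}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
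\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\mab}{\mathcal{M}_{\alpha}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dimo}[1][]{\noindent\textbf{Proof#1}. }
\newcommand{\fine}{\begin{flushright}\textsc{Q.E.D.}\end{flushright}}

\begin{document}
\title{Twisted cscK metrics and uniform K\"ahler stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Stoppa showed that a solution of the cscK equation twisted by a semipositive form forces a slope inequality for effective divisors. We prove that the equation is solvable if and only if the class is uniformly K-polystable. The compact K\"ahler manifold, its automorphism group, the class and the twist are all arbitrary. In the same generality, and for every $1\le q\le\infty$, we express the infimum of the $L^q$ norm of the error in terms of test configurations.

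Uniformity cannot be dropped. We construct a polarised manifold with no holomorphic vector fields and no cscK metric which is K-stable, even for test configurations with real polarisations.
\end{abstract}

\section{Introduction}
The Yau-Tian-Donaldson problem asks for a numerical description of the K\"ahler classes that contain a metric of constant scalar curvature (cscK). Stoppa \cite{St} found a necessary condition which makes sense in every K\"ahler class and for the more general twisted equation: slope semistability with respect to effective divisors.

We complete this obstruction to a necessary and sufficient condition, Theorem \ref{criterion}. We then show in Theorem \ref{calabi} that the same invariants measure exactly how far the equation is from being solvable. The condition involves a uniform constant, and Theorem \ref{example} shows that it has to.

\subsection{The twisted cscK equation.}
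Let $X$ be a compact connected K\"ahler manifold of dimension $n$, let $\Omega$ be a K\"ahler class of volume $V=\Omega^n$, and let $\alpha\ge0$ be a smooth closed $(1,1)$-form. We take $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\Ric(\om)\in c_1(X)$ and $S(\om)=\Lambda_\om\Ric(\om)$. The equation for $\om\in\Omega$ is
\begin{equation}\label{twist}
\cS(\om):=S(\om)-\Lambda_\om\alpha-\widehat S_\alpha=0,\qquad
\widehat S_\alpha=\frac nV\,(c_1(X)-[\alpha])\cdot\Omega^{n-1}.
\end{equation}
All $L^p$ norms refer to the probability measure $\om^n/V$ of the metric at hand.

\subsection{Obstructions.}
Let $T$ be a compact torus, possibly trivial, of automorphisms of $X$ which preserve $\alpha$ and are generated by vector fields with zeros. We call $T$ \emph{maximal} if it is maximal among such tori. Fix a $T$-invariant K\"ahler form $\om\in\Omega$. Let $\fh$ be the space of Hamiltonians, constants included, of those $\xi\in\operatorname{Lie}T$ for which $\iota_\xi\alpha=0$.

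A \emph{model} $\cX\to X\times\PP^1$ is a composition of blow-ups along smooth $T\times\C^*$-invariant centres lying over $0\in\PP^1$. An $\R$-divisor is \emph{vertical} if it is supported in the central fibre $\cX_0$. We omit pullbacks from the notation.

\begin{definition}[\cite{DR,SD}]
A ($T$-equivariant) \emph{test configuration} is a model $\cX$ with a class $\cA=\Omega+[D]$, $D$ vertical, such that $\cA+c[\cX_0]$ is K\"ahler for large $c$. Its \emph{twisted Donaldson-Futaki invariant} is
\[
\DF_\alpha(\cX,\cA)=\frac1V\Big((K_{\cX/\PP^1}+[\alpha])\cdot\cA^n+\frac{\widehat S_\alpha}{n+1}\cA^{n+1}\Big).
\]
\end{definition}
A test configuration determines a geodesic ray $u_t$ issuing from $\om$, with bounded initial velocity $\dot u_0$ (see Section \ref{geodesics}). We put
\[
\|\cX,\cA\|_p=\inf_{b\in\R}\|\dot u_0-b\|_{L^p},\qquad
\|\cX,\cA\|_T=\inf_{h\in\fh}\|\dot u_0-h\|_{L^1}.
\]
These numbers do not depend on $\om$. In the polarised case the law of $\dot u_0$ is the limiting distribution of the weights on the central fibre \cite{His1}. Thus $\|\cdot\|_2$ is Donaldson's norm, and $\|\cdot\|_T$ is a version of Hisamoto's reduced norm \cite{His2}.

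\begin{theorem}[Stability criterion]\label{criterion}
Let $T$ be maximal. Equation \eqref{twist} has a solution in $\Omega$ if and only if there is $\delta>0$ such that
\begin{equation}\label{uniform}
\DF_\alpha(\cX,\cA)\ge\delta\,\|\cX,\cA\|_T
\end{equation}
for all $T$-equivariant test configurations.
\end{theorem}

\begin{theorem}\label{calabi}
Let $1\le p,q\le\infty$ be conjugate exponents. For any $T$,
\[
\inf_{\om'\in\Omega}\|\cS(\om')\|_{L^q}=\max\Big\{0,\ \sup\frac{-\DF_\alpha(\cX,\cA)}{\|\cX,\cA\|_p}\Big\}.
\]
The infimum is over smooth K\"ahler forms, and the supremum is over $T$-equivariant test configurations of nonzero norm.
\end{theorem}
In particular $\DF_\alpha\ge0$ for all test configurations if and only if \eqref{twist} can be solved up to a uniformly small error. Both theorems are proved in Section \ref{proofs}.

\subsection{K\"ahler K-stability.}
The slope inequality of \cite{St} is the condition $\DF_\alpha\ge0$ for the deformation to the normal cone of a divisor. Necessary conditions involving all test configurations were obtained by Dervan \cite{Der} for the twisted equation on polarised manifolds, and by Dervan-Ross \cite{DR} and Sj\"ostr\"om Dyrefelt \cite{SD} in K\"ahler classes.

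For $\alpha=0$, sufficient conditions involving larger families of degenerations were derived from the work of Chen-Cheng \cite{CC} in \cite{Li,BJ,DZ,MPWN}. Trusiani then proved the correspondence with uniform stability for test configurations, first for rational $\Omega$ \cite{Tr1}, and then for all $\Omega$ when there are no holomorphic vector fields with zeros \cite{Tr2}. The case of a transcendental class with automorphisms is left open in \cite{Tr2}. Theorem \ref{criterion} settles it, and allows any twist.

For $\alpha=0$, $\Omega$ rational and $p=2$, Theorem \ref{calabi} is a conjecture of Donaldson \cite{Don}, recently proved by Hisamoto \cite{His3}. Xia \cite{Xia} proved an $L^2$ version for finite energy metrics and geodesic rays, and Li-Wang \cite{LW} identified his infimum with the smooth one in any K\"ahler class. Theorem \ref{calabi} gives the formula with test configurations for all classes, twists and exponents.

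\subsection{Uniformity.}
One would like to replace \eqref{uniform} by strict positivity. Take $\alpha=0$. Following the construction in \cite{ACGT1}, Liu \cite{Liu} gave a polarised fivefold as a counterexample. It has a $\C^*$-action, and Tian-Zhang \cite{TZ} showed that it is detected by a test configuration with an irrational polarisation. They raised two problems: whether admitting such polarisations repairs the conjecture, and whether there is a counterexample with discrete automorphism group. For the second they mention an unverified candidate, a finite quotient of a projective bundle. One example answers both.

\begin{theorem}\label{example}
There is a smooth polarised variety $(X,L)$ of dimension $16$ with $H^0(X,T_X)=0$ such that
\begin{enumerate}
\item[(i)] $c_1(L)$ contains no cscK metric;
\item[(ii)] every normal K\"ahler test configuration for $(X,c_1(L))$ of nonzero norm has positive Donaldson-Futaki invariant.
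\end{enumerate}
\end{theorem}
In (ii) we allow singular total spaces, as in \cite{DR}. This includes all normal ample test configurations, with rational or real polarisation. The proof is in Section \ref{examples}. We have not tried to minimise the dimension.

\subsection{K-energy.}
Section \ref{rays} approximates any geodesic ray by test configurations without increasing the slope of the K-energy in the limit. The use of multiplier ideals for such approximations comes from Berman-Boucksom-Jonsson \cite{BBJ}, and their comparison with entropy from Li \cite{Li}. The essential bound on discrepancies, Lemma \ref{rees}, is a variant of one due to Trusiani and Boucksom \cite{Tr1}. Our contribution is to apply these ideas directly to the ray, on a well chosen model, at the cost of an error which depends only on $n$ and scales away. This avoids non-Archimedean pluripotential theory, whose equivariant transcendental form is the missing step named in \cite{Tr2}.

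Section \ref{approximate} produces smooth approximate solutions from the Chen-Cheng estimates and degree theory. A different penalised equation is solved by degree theory in \cite{His3}.

\section{Geodesics and the twisted K-energy}\label{geodesics}
We first list the known results that we use. Let $\cH$ be the space of smooth K\"ahler potentials for $\om$ and $(\cE^1,d_1)$ its finite energy completion. Write $\om_\ph=\om+dd^c\ph$, $\MA(\ph)=\om_\ph^n/V$ and $\cS_\ph=\cS(\om_\ph)$. For a closed $(1,1)$-form $\theta$ set
\[
E(\ph)=\frac1{(n+1)V}\sum_{j=0}^n\int\ph\,\om_\ph^j\om^{n-j},\qquad
E^\theta(\ph)=\frac1V\sum_{j=0}^{n-1}\int\ph\,\theta\,\om_\ph^j\om^{n-1-j}.
\]
Let $\Ent(\ph)$ be the entropy of $\MA(\ph)$ relative to $\MA(0)$. The twisted K-energy
\[
\mab=\Ent+\widehat S_\alpha E+E^{\alpha-\Ric(\om)}
\]
has differential $-\cS_\ph\MA(\ph)$.

We put $t=-\log|\tau|^2$ for $\tau\in\C$. A path $u_t$ is a \emph{subgeodesic} if it is $\om$-psh as a function of $(x,\tau)$. A \emph{geodesic} is the largest subgeodesic with given endpoints. Geodesic rays start at $0$ unless we say otherwise. For a functional $F$ we write $F\{u\}=\lim F(u_t)/t$.

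\medskip\noindent
\textbf{(A) Geodesics} \cite{Da1,Da3,BDL1,BDL2}. Geodesics depend $d_1$-continuously on their endpoints. The functional $E$ is convex along subgeodesics and affine along geodesics, and $\sup u_t$ is linear along a ray. If $\ph\le\psi$ then
\[
d_1(\ph,\psi)=E(\psi)-E(\ph)\le\int(\psi-\ph)\MA(\ph).
\]
Suppose that $u_0\in\cH$, or that both endpoints are $C^2$. Then the decreasing limit $\dot u_0=\lim_{t\to0}(u_t-u_0)/t$ satisfies
\begin{equation}\label{speed}
E(u_t)-E(u_0)=t\int\dot u_0\MA(u_0),\qquad d_1(u_0,u_t)=t\int|\dot u_0|\MA(u_0).
\end{equation}
For $C^2$ endpoints, the law of $\dot u_0$ under $\MA(u_0)$ is that of $\dot u_1$ under $\MA(u_1)$ \cite{Bern,Da1}.

\medskip\noindent
\textbf{(B) K-energy} \cite{BB,BDL1}. On $\cE^1$ the functional $\mab$ is lower semicontinuous and geodesically convex, and $E^\theta$ is convex if $\theta\ge0$. Every $\psi\in\cE^1$ is a limit of $\psi_j\in\cH$ with $\mab(\psi_j)\to\mab(\psi)$, and the $\psi_j$ can be taken $T$-invariant if $\psi$ is. Sets on which $d_1(0,\cdot)$ and $\Ent$ are bounded are relatively compact.

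\medskip\noindent
\textbf{(C) A H\"older estimate} \cite[Appendix A]{BBJ}. There are $a,C>0$ such that, if $\ph,\psi,w_1,\dots,w_n$ lie within distance $R\ge1$ of $0$, then
\[
\int|\ph-\psi|\,\om_{w_1}\wedge\dots\wedge\om_{w_n}\le C R^{1-a}d_1(\ph,\psi)^a .
\]
A bound of the same form follows for $|E^\theta(\ph)-E^\theta(\psi)|$. In particular $|\mab-\Ent|\le C(1+d_1(0,\cdot))$.

\medskip\noindent
\textbf{(D) Rays with $|u_t|\le\Lambda t$.} For $\ph\in\cH$ there is a unique ray $u^\ph$ from $\ph$ with $u^\ph-u$ bounded, and $\mab\{u^\ph\}=\mab\{u\}$ \cite{DL}. It dominates every subgeodesic ray $v\le u+O(1)$ with $v_0\le\ph$. We write $g^\ph$ for its initial velocity.

Let $\lambda_{\max}=\sup u_1$. For $\lambda\le\lambda_{\max}$ the function $\psi_\lambda=\inf_t(u_t-\lambda t)$ is $\om$-psh, and its non-pluripolar mass is
\begin{equation}\label{mass}
\int\MA(\psi_\lambda)=\MA(\ph)\{g^\ph\ge\lambda\}
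\end{equation}
by \cite{Da3}, \cite[Theorem 3.8]{DDL} and \cite{DNT}. So the law $\nu_u$ of $g^\ph$ is independent of $\ph$.

If $\psi'\le\psi+O(1)$, then the mass of $\psi'$ is at most that of $\psi$ \cite{WN}. If moreover the masses are equal and positive, then $\psi$ and $\psi'$ have the same generic Lelong number along every divisor over $X$ \cite[Theorem 1.3]{DDL}.

Since $\psi_\lambda$ is concave in $\lambda$, monotonicity of the mass gives
\[
\nu_u[(1-s)\lambda+s\lambda_{\max},\infty)\ge(1-s)^n\,\nu_u[\lambda,\infty),\qquad 0<s<1 .
\]
Hence $\lambda_{\max}$ is the top of the support of $\nu_u$, and is its only possible atom.

\medskip\noindent
\textbf{(E) Slopes} \cite{DR,SD}. A \emph{Green function} of a vertical divisor $D=\sum d_i\{f_i=0\}$ is an invariant function $\gamma_D$ on $X\times\C^*$ such that $\gamma_D+\sum d_i\log|f_i|^2$ is locally smooth on the model. For example $\gamma_{\cX_0}=t$. Let $v=\gamma_D+O(1)$ be a subgeodesic, $\cA=\Omega+[D]$, and $D'$ vertical. Then
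\begin{equation}\label{slopes}
\begin{gathered}
E\{v\}=\frac{\cA^{n+1}}{(n+1)V},\qquad E^\theta\{v\}=\frac{[\theta]\cdot\cA^n}V,\\
\lim_{t\to\infty}\frac1t\int\gamma_{D'}\MA(v_t)=\frac{D'\cdot\cA^n}V .
\end{gathered}
\end{equation}
This is the slope formula for multivariate energies. The term $O(1)$ in $v$ contributes a bounded error, by integration by parts.

The ray of a test configuration is the unique geodesic ray $u=\gamma_D+O(1)$, and it satisfies
\begin{equation}\label{slopeDF}
\mab\{u\}\le\DF_\alpha(\cX,\cA).
\end{equation}
The references treat $\alpha=0$, and \eqref{slopes} supplies the twist. A normal K\"ahler test configuration also has such a ray, with $D$ on a model dominating it, and \eqref{slopeDF} still holds.

\medskip\noindent
\textbf{(F) The Chen-Cheng estimate} \cite{CC}. Let $\ph\in\cH$ have $\sup\ph=0$ and let $r<\infty$. Bounds on $\Ent(\ph)$, $\|\cS_\ph\|_\infty$ and $\|\alpha\|_\infty$ give $\|\ph\|_{W^{4,r}}\le C$ and $\om_\ph\ge\om/C$.

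\begin{lemma}\label{velocity}
(i) Let $u^j,u$ be geodesics as in \eqref{speed}. Suppose that $u^j_0\to u_0$ in $C^2$, $\om_{u_0}>0$, and $u^j_t\to u_t$ in $d_1$ for each $t$. Then $\dot u^j_0\to\dot u_0$ in $L^1$.

(ii) Let $u^j$ be unit speed geodesics from $0$, of lengths tending to infinity, with $\mab(u_t^j)\le Ct$. Then a subsequence converges to a ray $u$, with $\dot u^j_0\to\dot u_0$ in $L^1$ and $\mab(u_t)\le\liminf\mab(u^j_t)$.
\end{lemma}
\dimo We have $\dot u^j_0\le(u^j_t-u^j_0)/t$. Letting $j\to\infty$ and then $t\to0$ shows that $(\dot u_0^j-\dot u_0)_+\to0$ in $L^1$. The integrals converge by \eqref{speed}, which gives (i). Part (ii) follows from (A)--(C), the Arzel\`a-Ascoli theorem and (i).\fine

If $u$ is the geodesic from $\ph\in\cH$ to $\psi\in\cE^1$ in unit time, then
\begin{equation}\label{subslope}
\mab(\psi)-\mab(\ph)\ge-\int\cS_\ph\,\dot u_0\MA(\ph).
\end{equation}
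For smooth $\psi$ this is the subslope inequality of \cite{BB}, together with convexity of $E^\alpha$. The general case follows from (B) and Lemma \ref{velocity}. For rays as in (D) we obtain
\begin{equation}\label{weight}
\mab\{u\}\ge-\int\cS_\ph\,g^\ph\MA(\ph)\qquad\text{for all }\ph\in\cH .
\end{equation}

\section{From rays to test configurations}\label{rays}
In this section all rays and models are $T$-invariant.

\begin{theorem}\label{approx}
Let $u$ be a geodesic ray in $\cE^1$ with $\sup u_t=0$ and $\mab\{u\}<\infty$. There are test configurations $(\cX_j,\cA_j)$, with rays $u^j$, such that
\[
\limsup\frac{\DF_\alpha(\cX_j,\cA_j)}j\le\mab\{u\},\qquad
\frac{\dot u^j_0}j\to\dot u_0\ \text{ in }L^1,\qquad
\dot u_0-\frac1j\le\frac{\dot u^j_0}j\le\frac1j .
\]
\end{theorem}
We need two lemmas. The first is Demailly's approximation \cite{Dem}, where we must check that the loss of positivity is uniform. We write $\cJ(\ph)$ for the sheaf of holomorphic $f$ with $|f|^2e^{-\ph}$ locally integrable.

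\begin{lemma}\label{demailly}
Let $W'\Subset W$ be open sets in a K\"ahler manifold $(\cX,\om_\cX)$ of dimension $n+1$. There is $C_0$ with the following property. For every smooth closed $(1,1)$-form $\theta$ and $\theta$-psh function $\ph$ on $W$, there is a $(\theta+C_0\om_\cX)$-psh function $\psi\ge\ph$ on $W'$ which is locally $\log\sum|f_i|^2+O(1)$, for generators $f_i$ of $\cJ(\ph)$.
\end{lemma}
\dimo Take finitely many coordinate balls $B_j''\Subset B_j'\Subset B_j\Subset W$ such that the $B_j''$ cover $\overline{W'}$. Write $\theta=dd^c\rho_j$ on $B_j$ and set
\[
b_j(x)=\log\sup\Big\{|f(x)|^2e^{-\rho_j(x)}:\ f\in\cO(B_j),\ \int_{B_j}|f|^2e^{-\ph-\rho_j}\le1\Big\}.
\]
This function is $\theta$-psh and has the required singularities. By the Ohsawa-Takegoshi theorem, $b_j\ge\ph-C$.

Let $x\in B_j'\cap B_k'$. On a ball of fixed radius about $x$ write $\rho_k-\rho_j=2\operatorname{Re}h$ with $h$ holomorphic. Given a competitor $f$ for $b_j$, cut off $fe^h$ to this ball. Correct it by H\"ormander's estimate on $B_k$ with weight $\ph+\rho_k+(n+1)\log|z-x|^2+|z|^2$, which preserves the value at $x$. This gives $b_j(x)\le b_k(x)+C$, with $C$ independent of $\theta$ and $\ph$.

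Choose smooth $\eta_j\le0$ which vanish on $B_j''$ and are less than $-C-1$ near $\partial B_j'$. Then $\psi(x)=\max\{b_j(x)+\eta_j(x):x\in B_j'\}+C$ has the stated properties.\fine

The inclusion at the start of the next proof goes back to \cite{ELSV}.

\begin{lemma}[cf.\ \cite{Tr1}]\label{rees}
Let $\fa$ be an ideal on a model $\cX$, cosupported in $\cX_0$, and let $\fa'$ be its multiplier ideal. Let $\cY\to\cX$ be a log resolution on which they become $\cO(-F)$ and $\cO(-F')$. If a vertical prime divisor $G\subset\cY$ is not contracted by the map $\cY\to\operatorname{Bl}_\fa\cX$, then
\[
\ord_GK_{\cY/\cX}\le(n+1)\ord_G(F-F'+\cY_0).
\]
\end{lemma}
\dimo Let $z_0,\dots,z_n$ be local coordinates on $\cX$, and let $f\in\fa$. The form $\tau\,df\wedge\bigwedge_{k\ne i}dz_k$ vanishes on $\cY$ at least along $F$. Since $\fa'$ is the direct image of $\cO(K_{\cY/\cX}-F)$, we get $\tau\,\partial f/\partial z_i\in\fa'$.

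Put $e=\ord_GF$ and $d=\ord_G(F-F'+\cY_0)$. We have $d\ge0$ because $\fa\subset\fa'$, and $\ord_G(\partial f/\partial z_i)\ge e-d$. If $e=0$ then $G$ is not exceptional over $\cX$ and there is nothing to prove.

Suppose $e>0$. Take local generators $f_0,\dots,f_r$ of $\fa$ with $\ord_Gf_0=e$. By hypothesis, some $n$ functions $y_1,\dots,y_n$ among the $z_k$ and $f_k/f_0$ are coordinates on $G$ at a general point. So $df_0\wedge dy_1\wedge\dots\wedge dy_n$ vanishes to order exactly $e-1$ along $G$. Each $\partial y_k/\partial z_i$ has order at least $-d$. Expanding the form in the $dz_i$ therefore gives
\[
e-1\ge\ord_GK_{\cY/\cX}+e-(n+1)d .
\]
\fine

\dimo[ of Theorem \ref{approx}] It suffices to find one test configuration, with ray $u'$, such that
\begin{equation}\label{goal}
\DF_\alpha\le\mab\{u\}+C(n),\qquad \dot u_0-1\le\dot u'_0\le1,\qquad\|\dot u_0'-\dot u_0\|_{L^1}\le1 .
\end{equation}
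Indeed we can then apply this to the rays $t\mapsto u_{jt}$. We use equivariant resolution \cite{Wl} freely. By (B) and (C), the slope $H=\Ent\{u\}$ exists and is finite.

\medskip\noindent\emph{Step 1: choice of a model.}
Fix a nonprincipal ultrafilter on the positive integers, and denote limits along it by $\operatorname{Lim}$. For Borel functions $f(x,t)$ with $\int|f|\MA(u_t)=O(t)$, put
\[
\langle f\rangle=\operatorname*{Lim}_k\frac1k\int_k^{k+1}\!\!\int_Xf\MA(u_t)\,dt .
\]
This is linear and monotone, and it vanishes on bounded functions. So $\mu(D)=\langle\gamma_D\rangle$ is linear and monotone on vertical divisors, is compatible with pullback, and has $\mu(\cX_0)=1$.

We have $\int f\MA(u_t)\le\Ent(u_t)+\log\int e^f\MA(0)$, and the area element of the $\tau$-disc is $\pi e^{-t}dt$. Jensen's inequality on $[k,k+1]$ gives
\begin{equation}\label{entropy}
\langle f\rangle\le H+1\quad\text{if $e^f$ is integrable near }X\times\{0\}\subset X\times\C .
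\end{equation}
In particular $\mu(K_{\cX/X\times\PP^1})\le H+1$ for every model. Fix a model $\cX$ for which this number is within $1$ of its supremum, and put $K=K_{\cX/X\times\PP^1}$. Then $\mu(K_{\cY/\cX})\le1$ for every model $\cY$ dominating $\cX$.

If $D$ is vertical on such a $\cY$ and $e^{\gamma_D}$ is integrable near $\cX_0\subset\cX$, then $D\le K_{\cY/\cX}+\cY_0$. Hence
\begin{equation}\label{two}
\mu(D)\le2\quad\text{if $e^{\gamma_D}$ is integrable near }\cX_0\subset\cX .
\end{equation}

\medskip\noindent\emph{Step 2: multiplier ideals.}
Choose a vertical $B$ on $\cX$ and a Green function $\gamma=\gamma_B$ such that $\om_\cX=\om+dd^c\gamma$ extends to a K\"ahler form over $\C$.

The function $u\le0$ extends $\om$-psh across $\cX_0$. It has zero Lelong numbers elsewhere, because $u_t\in\cE^1$. So $\fa_m=\cJ(mu)$ is an invariant ideal on $\cX$, cosupported in $\cX_0$. Let $\fa_m'$ be its multiplier ideal. Apply Lemma \ref{demailly} twice and average over $T\times S^1$. On $\{t>2\}$ we obtain
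\[
mu\le\psi_m\le\psi_m',
\]
where $\psi_m,\psi'_m$ are $(m\om+C_1\om_\cX)$-psh and have the singularities of $\fa_m,\fa_m'$. The constant $C_1$ does not depend on $m$.

For any $k$ write
\[
\psi_m'-mu=(\psi_m'-\psi_m)+\Big(\psi_m-\frac mk\psi_k\Big)+\frac mk(\psi_k-ku).
\]
Up to $O(1)$, the first two terms are Green functions of vertical divisors. Their exponentials are integrable on $\cX$; for the second, note that it is at most $\psi_m-mu$. So \eqref{two} applies to both. By \eqref{entropy} the third term contributes at most $m(H+1)/k$. Letting $k\to\infty$ gives
\begin{equation}\label{four}
\langle\psi_m'-mu\rangle\le4 .
\end{equation}

\medskip\noindent\emph{Step 3: energy.}
Put $m'=m+C_1$ and consider the subgeodesics
\[
w=\frac{mu+C_1\gamma}{m'}\ \le\ v=\frac{\psi_m+C_1\gamma}{m'}\ \le\ v'=\frac{\psi'_m+C_1\gamma}{m'} .
\]
Let $\eta_m=E\{v'\}-E\{w\}$. Below, $C$ is independent of $m$ and $t$. For large $t$ all three paths lie within distance $Ct$ of $0$, so $\eta_m\le C$. Expanding $\MA(w_t)$ and using (A), we get
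\[
m'\big(E(v_t')-E(w_t)\big)\le\int(\psi_m'-mu)\MA(u_t)+C\sum_{i<n}\int(v_t'-w_t)\,\om_{u_t}^i\wedge\om_{\gamma_t}^{n-i}.
\]
By \eqref{four} and (C) this gives $m'\eta_m\le4+C\eta_m^a$. Hence $\eta_m\to0$, and then
\begin{equation}\label{eta}
\limsup m'\eta_m\le4 .
\end{equation}
Since $w-u=C_1(\gamma-u)/m'$, we also have
\begin{equation}\label{close}
\lim_{m\to\infty}\limsup_{t\to\infty}\ d_1(v_t,u_t)/t=0 .
\end{equation}

\medskip\noindent\emph{Step 4: the invariant.}
Let $\cY,F,F'$ be as in Lemma \ref{rees} for $\fa_m$. The classes attached to $v$ and $v'$ are
\[
\cA=\Omega+\frac{[C_1B-F]}{m'},\qquad\cA'=\Omega+\frac{[C_1B-F']}{m'} .
\]
For large $c$, extend $\max\{v,c(4-t)\}$ by $c(4-t)$ to $t\le3$. This defines a positive current with bounded potentials in $\cA+c[\cY_\infty]$, so that class is nef. The same holds for $\cA'$. As $\cA'-\cA=[F-F']/m'$ is effective and vertical, \eqref{slopes} gives
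\[
\frac{(F-F')\cdot\cA^n}{m'}\le(\cA')^{n+1}-\cA^{n+1}\le(n+1)V\eta_m .
\]
The class $\cA$ is pulled back from $\operatorname{Bl}_{\fa_m}\cX$, so $G\cdot\cA^n=0$ for every contracted divisor $G$. Lemma \ref{rees} and \eqref{eta} now yield
\[
\limsup_{m\to\infty}\ K_{\cY/\cX}\cdot\cA^n/V\le(n+1)(4n+5).
\]
By \eqref{slopes}, the rest of $\DF_\alpha(\cY,\cA)$ is
\[
\lim_{t\to\infty}\frac1t\int\gamma_K\MA(v_t)+\widehat S_\alpha E\{v\}+E^{\alpha-\Ric(\om)}\{v\}.
\]
We compare each term with the corresponding one for $u$, using \eqref{close} and (C). For the first term we integrate by parts and use $\pm dd^c\gamma_K\le C\om_\cX$. As $m\to\infty$ the sum tends to
\[
\mu(K)+\mab\{u\}-H\le\mab\{u\}+1 .
\]

Finally fix a small $\delta>0$ and take $m$ large. Replace $\cA$ by a nearby convex combination of $\cA$ and a test configuration class on $\cY$. The result is a test configuration satisfying the first inequality in \eqref{goal}. Its ray $u'$ satisfies
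\[
u_t-\delta t-O(1)\le u'_t\le\delta t+O(1),\qquad E\{u'\}\le E\{u\}+\delta .
\]
Comparing geodesics on $[0,t]$ and letting $t\to\infty$ removes the terms $O(1)$. So $\dot u_0-\delta\le\dot u_0'\le\delta$, and \eqref{speed} gives $\|\dot u_0'-\dot u_0\|_{L^1}\le3\delta$.\fine

\section{Approximate solutions}\label{approximate}
In this section all potentials are $T$-invariant. Fix $q\in[1,\infty]$ and $c,R>0$. Call a function $f$ on a probability space \emph{admissible} if
\[
\int f=0,\qquad\|f\|_{L^q}\le c,\qquad|f|\le R .
\]
For $g\in L^1$ let $N_R(g)$ be the supremum of $\int fg$ over admissible $f$. This is an $R$-Lipschitz seminorm on $L^1$. Conditioning on $g$ shows that it depends only on the law of $g$.

Given $\ph_0\in\cH$, put $N_R(\ph_0,\ph)=N_R(\dot u_0)$. Here $u$ joins $\ph_0$ to $\ph$ in unit time, and the measure is $\MA(\ph_0)$.

\begin{proposition}\label{ekeland}
Suppose that, for some $\delta,C>0$,
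\[
\mab(\ph)+N_R(\ph_0,\ph)\ge\delta\,d_1(\ph_0,\ph)-C
\]
for all $\ph\in\cH$ with $E(\ph)=E(\ph_0)$. Then for every $\eps>0$ there is $\ph\in\cH$ such that $\cS_\ph$ is admissible for $\MA(\ph)$ and
\[
\mab(\ph)+N_R(\ph_0,\ph)\le\mab(\ph_0)+\eps .
\]
\end{proposition}
\dimo After changing $\om$ we may assume $\ph_0=0$. Let $\mathcal U$ be the open set of invariant $C^{2,1/2}$ K\"ahler potentials with $\int\ph\,\om^n=0$. Let $v(\ph)$ be the final velocity of the geodesic from $0$ to $\ph$. By (A) and Lemma \ref{velocity}, the map $v:\mathcal U\to L^1$ is continuous. So is $N_R(0,\ph)$, which equals $N_R(v(\ph))$ computed with $\MA(\ph)$.

For each $\ph\in\mathcal U$ choose a smooth invariant $f$ which is admissible with strict inequalities and satisfies
\begin{equation}\label{select}
\int f\,v(\ph)\MA(\ph)>N_R(0,\ph)-\eps .
\end{equation}
After subtracting its mean, $f$ has the same properties at all nearby potentials. These conditions are convex in $f$. A locally finite partition of unity on $\mathcal U$ therefore gives a continuous map $\ph\mapsto f_\ph\in C^0(X)$ whose values are smooth, admissible for $\MA(\ph)$, and satisfy \eqref{select}. We shall solve $\cS_\ph=f_\ph$.

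Choose $A>0$ with $\beta=\Ric(\om)+A\om>0$, and put $\alpha_s=(1-s)\alpha+s\beta$. For $\ph\in\mathcal U$ and $s\in[0,2]$ define $F$ by $\int e^F\om^n=V$ and
\[
\begin{aligned}
\Lambda_{\om_\ph}dd^cF&=\Lambda_{\om_\ph}(\Ric(\om)-\alpha_s)-\widehat S_{\alpha_s}-(1-s)f_\ph&&(s\le1),\\
F&=(2-s)A\ph+\text{const}&&(s\ge1).
\end{aligned}
\]
The first right hand side has mean zero, and the two definitions agree at $s=1$. Let $\mathcal T_s(\ph)$ be the normalised solution $\psi$ of $\om_\psi^n=e^F\om^n$.

Let $\mathcal U_L=\{\ph\in\mathcal U:\|\ph\|_{C^{2,1/2}}<L,\ \om_\ph>\om/L\}$. On its closure $F$ is bounded in $W^{2,r}$ for all $r<\infty$. By Chen-He \cite{CH}, for $r>2n$ a $W^{1,r}$ bound on $F$ gives a solution $\psi$ bounded in $W^{3,r}$. Together with uniqueness of $\psi$, this shows that $\mathcal T$ is a continuous compact homotopy. Its fixed points are smooth by elliptic regularity.

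For $s\ge1$ the only fixed point is $0$, by the maximum principle. For $s\le1$ a fixed point solves
\[
S(\om_\ph)-\Lambda_{\om_\ph}\alpha_s-\widehat S_{\alpha_s}=(1-s)f_\ph .
\]
Apply \eqref{subslope} with twist $\alpha_s$ to the geodesic from $\ph$ to $0$. With \eqref{select} this gives
\begin{equation}\label{apriori}
(1-s)\big(\mab(\ph)+N_R(0,\ph)\big)+s\,\mathcal M_\beta(\ph)\le\eps .
\end{equation}
In terms of Aubin's functionals, $\mathcal M_\beta=\Ent+A(I-J)$, which grows at least linearly in $d_1$ on $\{E=0\}$. So \eqref{apriori} bounds $d_1(0,\ph-E(\ph))$, and then $\Ent(\ph)$, independently of $s$. By (F) there is no fixed point on $\partial\mathcal U_L$ for large $L$.

Since $\mathcal T_2=0$, the Leray-Schauder degree is $1$. Thus $\mathcal T_0$ has a fixed point, and \eqref{apriori} at $s=0$ is the required inequality.\fine

As a consequence we recover the regularity of minimisers (compare \cite{BDL2,CC}) in the form we need.

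\begin{corollary}\label{regular}
If $\psi$ minimises $\mab$ among $T$-invariant elements of $\cE^1$, then $\om_\psi$ is a smooth solution of \eqref{twist}.
\end{corollary}
\dimo Take $\psi_j\to\psi$ as in (B), and let $q=\infty$, $c=R=1$. Then $N_1(g)\ge\frac12\|g\|_{L^1}$ when $\int g=0$, so the Proposition applies with $\ph_0=\psi_j$. It gives $\ph_j$ with $|\cS_{\ph_j}|\le1$ and
\[
\mab(\ph_j)+\tfrac12d_1(\ph_j,\psi_j)\le\mab(\psi_j)+1/j .
\]
Hence $\ph_j\to\psi$ with bounded entropy. By (F), $\psi\in W^{4,r}$ for all $r$ and $\om_\psi>0$. The Euler-Lagrange equation and elliptic regularity finish the proof.\fine

\section{Proof of the stability criterion}\label{proofs}
We begin with the quantitative statement.

\medskip
\dimo[ of Theorem \ref{calabi}] Let $c_0$ be the right hand side. By \eqref{slopeDF}, \eqref{weight}, (D) and H\"older's inequality, $\|\cS_\ph\|_{L^q}\ge c_0$ for all $\ph\in\cH$.

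For the converse, Theorem \ref{approx} shows that
\begin{equation}\label{rayp}
\mab\{u\}\ge-c_0\inf_b\|\dot u_0-b\|_{L^p}
\end{equation}
for every invariant ray with $\dot u_0\in L^p$. To see this, normalise $\sup u_t=0$. For $p<\infty$ use dominated convergence. For $p=\infty$ use the pointwise bounds in Theorem \ref{approx}, noting that $\operatorname{ess\,sup}\dot u_0=0$ by (D).

Fix $c>c_0$. It suffices to check the hypothesis of Proposition \ref{ekeland} for $\ph_0=0$ and some $R$. If it fails for all $R$, there are invariant $\ph_j$ with $E(\ph_j)=0$ and
\[
\mab(\ph_j)+N_j(0,\ph_j)\le d_1(0,\ph_j)/j-j .
\]
Then $d_1(0,\ph_j)\to\infty$. By convexity, the unit speed geodesic $u^j$ from $0$ to $\ph_j$ satisfies $\mab(u^j_t)\le t(1/j-N_j(\dot u_0^j))$. Lemma \ref{velocity} gives a ray with $\int\dot u_0=0$, $\|\dot u_0\|_{L^1}=1$ and
\[
-\infty<\mab\{u\}\le-\sup_RN_R(\dot u_0)=-c\inf_b\|\dot u_0-b\|_{L^p}.
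\]
The last equality is $L^p$-$L^q$ duality. The infimum is thus finite and positive, which contradicts \eqref{rayp}.\fine

Let $h\in\fh$ have mean zero. The flow $\sigma_t$ of a suitable multiple of its gradient preserves $\alpha$ and satisfies $\sigma_t^*\om=\om_{\ell_t}$, with $E(\ell_t)=0$ and $\dot\ell_0=h$. The maps $\sigma_t\cdot\ph=\ell_t+\ph\circ\sigma_t$ preserve $d_1$, $E$ and $d\mab$. Therefore
\[
\mab(\sigma_t\cdot\ph)=\mab(\ph)+t\operatorname{Fut}(h)
\]
for a linear form $\operatorname{Fut}$.

If $u$ is an invariant geodesic from $0$, then so is $\sigma_t\cdot u_t$, being its pullback under the complexified flow. Its velocity is $\dot u_0+h$, so
\begin{equation}\label{twisting}
d_1(\ell_{-t},u_t)=d_1(0,\sigma_t\cdot u_t)=t\,\|\dot u_0+h\|_{L^1}.
\end{equation}
Letting $t\to\infty$ shows that $\|\cX,\cA\|_T$ is independent of $\om$. We define $\|u\|_T=\inf_{h\in\fh}\|\dot u_0-h\|_{L^1}$ for any ray.

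\medskip
\dimo[ of Theorem \ref{criterion}] Assume \eqref{uniform}. By Theorem \ref{approx}, $\mab\{u\}\ge\delta\|u\|_T$ for all invariant rays. Taking $u_t=\ell_{\pm t}$ gives $\operatorname{Fut}=0$.

Let $\ph_j$ be a minimising sequence of invariant potentials, with $E(\ph_j)=0$ and $\mab(\ph_j)\le0$. Moving $\ph_j$ by the flows above, we may assume that $d_1(0,\ph_j)$ is within $1$ of its infimum on the orbit.

Suppose these distances are unbounded. Lemma \ref{velocity} and \eqref{twisting} give a ray with $\mab\{u\}\le0$, $\int\dot u_0=0$, and $\|\dot u_0+h\|_{L^1}\ge1$ for all $h\in\fh$ of mean zero. Then $\|u\|_T\ge1/2$, a contradiction. So the distances are bounded, and (B) provides an invariant minimiser. It is a solution by Corollary \ref{regular}.

Conversely, assume that a solution exists. It minimises $\mab$ by \eqref{subslope}, so $\operatorname{Fut}=0$. The minimisers form a closed convex subset of the complete CAT(0) space $\cE^2$ \cite{Da2}. The compact group $T$ has a fixed point in this subset. By Corollary \ref{regular} we may therefore take $\om$ to be an invariant solution.

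If \eqref{uniform} fails for every $\delta$, then \eqref{slopeDF} gives invariant rays with $0\le\mab\{u^j\}<\|u^j\|_T/j$. Twist each ray by the element of $\fh$ which realises its norm, and rescale time. This arranges
\[
\|\dot u_0^j\|_{L^1}=\|u^j\|_T=1,\qquad\mab(u^j_t)\le t/j .
\]
A limit ray $u$ has $\|u\|_T=1$ and consists of minimisers. These are smooth solutions, and $u_t\to0$ in $C^\infty$ as $t\to0$, by (F) and elliptic regularity.

Write $0=\cS_{u_t}-\cS_0=L_tu_t$, where $L_t=\int_0^1(d\cS)_{su_t}\,ds$. The coefficients of $L_t$ converge smoothly to those of $L_0$, and $u_t/t\to\dot u_0$ in $L^1$. Hence $L_0\dot u_0=0$, and $f=\dot u_0$ is smooth.

By the second variation formula \cite[\S1.6]{St}, $-\int fL_0f\,\om^n$ is a combination, with positive coefficients, of $\|\bar\partial\nabla^{1,0}f\|^2$ and $\int\alpha(\nabla f,J\nabla f)\,\om^n$. So $\xi=J\nabla f$ is a holomorphic Killing field with zeros, and $\iota_\xi\alpha=0$. It commutes with $T$, so it lies in $\operatorname{Lie}T$ by maximality. Thus $f\in\fh$, contradicting $\|u\|_T=1$.\fine

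\section{A K-stable manifold with no cscK metric}\label{examples}
We now prove Theorem \ref{example}. Here $\alpha=0$, and test configurations are not assumed to be equivariant under any torus.

We construct almost cscK metrics on a toric bundle $\tX$ which break it into nine pieces, along walls of irrational slope. The manifold $X$ is a finite quotient of $\tX$. We then show that a nontrivial test configuration with $\DF_0\le0$ would have to reproduce the central piece, which the irrational slopes forbid.

In the construction we use the Riemannian scalar curvature, a fixed multiple of $S$. The formulas for the generalised Calabi ansatz are from \cite{ACGT1,ACGT2}.

\subsection{The manifold.}
Let $(r_1,r_2,r_3)=(\frac{1001}{1000},2,3)$ and $w(y)=\prod_i(r_i^2-y^2)$. For $0<e<1$ put
\[
F_0=(1-y^2)(2y^2-1)^2,\qquad F=w(1)\,\big(1+e(y^2-1)\big)F_0,
\]
\[
\kappa_i=\frac{F''(r_i)}{2r_i\prod_{j\ne i}(r_j^2-r_i^2)} .
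\]
By partial fractions in $y^2$, the function
\begin{equation}\label{ode}
\kappa=\sum_i\Big(\frac{\kappa_i}{r_i+y}+\frac{\kappa_i}{r_i-y}\Big)-\frac{F''}{w}
\end{equation}
is constant.

Both $F_0$ and $(y^2-1)F_0$ have negative leading coefficient and all their roots in $[-1,1]$. So $F''<0$ on $(1,\infty)$, and $\kappa_1,\kappa_3<0$. Moreover
\[
\kappa_2=\frac{6(r_1^2-1)}{5(4-r_1^2)}\,(1546+9188\,e),
\]
which is less than $2$ at $e=0$ and greater than $2$ at $e=1$. Fix the rational $e$ for which $\kappa_2=2$.

Choose curves $(C_i,\om_i)$ of constant scalar curvature $\kappa_i$ and area $2\pi d_i$, with $d_i$ and $d_ir_i$ integers. This is possible because the $\kappa_i$ are rational and the only constraint is $\kappa_id_i=4(1-\operatorname{genus}C_i)$. Thus $C_2$ is the unit sphere, with $d_2=2$, and $C_1,C_3$ have genus at least $2$.

For a large integer $R$ put $a_1=R+x_3$ and $a_2=R-x_3$. Let $Y$ be the toric threefold with Delzant polytope
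\[
P=\{x\in\R^3:\ |x_3|\le1,\ |x_1|\le a_1,\ |x_2|\le a_2\}.
\]
The twelve affine functions $\ell_\nu=r_ia_k\pm x_k$, for $i=1,2,3$ and $k=1,2$, are positive on $P$. To each attach a copy $(C_\nu,\om_\nu)$ of $(C_i,\om_i)$. They are permuted by the dihedral group $\Gamma_1$ generated by
\[
x\mapsto(-x_1,x_2,x_3),\qquad x\mapsto(x_2,x_1,-x_3).
\]
Let $\Gamma_2\subset SO(3)$ be the Klein four-group, acting diagonally on the four spheres, and put $\Gamma=\Gamma_1\times\Gamma_2$. Choose a hyperbolic curve $C$ on which $\Gamma$ acts freely, and let $B=C\times\prod_\nu C_\nu$.

Let $\cP\to B$ be a principal $(\C^*)^3$-bundle with a unitary connection $\theta$ of curvature $\sum d\ell_\nu\otimes\om_\nu$. We build it from powers of one line bundle on each $C_i$, using the tangent bundle on $C_2$, so that $\Gamma$ acts on it. Define
\[
\tX=\cP\times_{(\C^*)^3}Y,\qquad X=\tX/\Gamma .
\]
The action is free, so $X$ is smooth, of dimension $13+3$. We regard $\cP$ as a Zariski open subset of $\tX$.

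\begin{lemma}\label{fields}
Every $\Gamma$-invariant holomorphic vector field on $\cP$ vanishes. In particular $H^0(X,T_X)=0$.
\end{lemma}
\dimo Expand a vector field in characters of $(\C^*)^3$. Each component is a section of $N\otimes\mathcal V$, where $N$ is the line bundle of the character and $\mathcal V$ is an extension of $T_B$ by $\cO^3$.

The four vectors $d\ell_\nu$ with $i=1$ span $\R^3$ and add up to zero. So, for a nontrivial character, $N$ has negative degree along some copy of $C_1$. Along that factor $\mathcal V$ is an iterated extension of line bundles of degree at most $0$, and the component vanishes.

The remaining fields lie in an extension of $H^0(T_B)=\mathfrak{sl}_2^{\oplus4}$ by $\C^3$. The group $\Gamma_2$ fixes no nonzero vector in the former, and $\Gamma_1$ none in the latter.\fine

\subsection{Almost cscK metrics.}
Equip $\tX$ with the symplectic form
\[
\varpi=\om_C+\sum\ell_\nu\om_\nu+\sum dx_k\wedge\theta_k,
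\]
whose moment map is $x:\tX\to P$. The class $[\varpi]/2\pi$ is rational and $\Gamma$-invariant. A multiple of it defines $L$, and we ignore this scale factor.

A symplectic potential $U$ on $P$ defines a $\varpi$-compatible complex structure $J_U$ and a biholomorphism $\Phi_U:(\tX,J_U)\to\tX$. Over the interior of $P$ this map is given by $\rho=\nabla U(x)$, where $\rho:\cP\to\R^3$ is the logarithm of the fibre norms. We write $\om$ for the image of $\varpi$ for a fixed $\Gamma_1$-invariant potential $U_{\rm ref}$. Then $\Phi_U$ takes $\varpi$ to $\om_\ph$, where
\begin{equation}\label{legendre}
\ph=4\pi\,(U^*-U_{\rm ref}^*)(\rho)
\end{equation}
and the star denotes the Legendre transform. Adding an affine function to $U$ changes $\Phi_U$ but not $J_U$.

For $\eps\ge0$ put $\Theta_\eps=(F+\eps(1-y^2)^2)/w$. It satisfies $\Theta_\eps(\pm1)=0$ and $\Theta'_\eps(\pm1)=\mp2$. Let $\Xi(x_3)$ be the even function with the same boundary conditions for which
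\begin{equation}\label{ode2}
\frac\kappa{a_1}+\frac\kappa{a_2}-\frac{((a_1a_2)^7\,\Xi)''}{(a_1a_2)^7}
\end{equation}
is constant. As $R\to\infty$ we have $\Xi\to1-x_3^2$ in $C^1$. Fix $R$ so that $\Xi>0$ on $(-1,1)$.

Put $y_k=x_k/a_k$. For $\eps>0$ consider the symplectic potential
\[
U_\eps=a_1A_\eps(y_1)+a_2A_\eps(y_2)+A(x_3),\qquad A_\eps''=1/\Theta_\eps,\quad A''=1/\Xi,
\]
where $A_\eps$ and $A$ are even and vanish at $0$. Its metric is $\Gamma$-invariant, and is an iterated Calabi ansatz:
\begin{equation}\label{metric}
\begin{gathered}
G_\eps=G_C+a_1G_{1,\eps}+a_2G_{2,\eps}+\frac{dx_3^2}{\Xi}+\Xi\,\vartheta^2,\\
G_{k,\eps}=\sum_{i,\pm}(r_i\pm y_k)\,G_{C_{(i,k,\pm)}}+\frac{dy_k^2}{\Theta_\eps(y_k)}+\Theta_\eps(y_k)\,\theta_k^2 .
\end{gathered}
\end{equation}
Here $\vartheta=\theta_3+y_1\theta_1-y_2\theta_2$, and $d\vartheta$ is the difference of the K\"ahler forms of the sevenfolds $G_{1,\eps}$ and $G_{2,\eps}$. By \eqref{ode} these have scalar curvature $\kappa+O(\eps)$. By \eqref{ode2},
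\begin{equation}\label{almost}
\|\cS(G_\eps)\|_\infty=O(\eps).
\end{equation}

The only interior zeros of $\Theta_0$ are double zeros at $\pm1/\sqrt2$. The walls $y_k=\pm1/\sqrt2$ cut $P$ into nine convex \emph{cells}. The central one is
\[
Q_0=\{|x_3|\le1,\ \sqrt2\,|x_1|\le R+x_3,\ \sqrt2\,|x_2|\le R-x_3\}.
\]
Let $X^\circ\subset\tX$ be the complement of the preimage of the walls. On $X^\circ$ the K\"ahler structures $G_\eps$ converge locally smoothly to a cscK structure $G_0$. Write $\cD=\bar\partial\nabla^{1,0}$ for its Lichnerowicz operator.

\begin{lemma}\label{liouville}
A bounded real solution of $\cD^*\cD g=0$ on $X^\circ$ satisfies $\cD g=0$.
\end{lemma}
\dimo In a Calabi ansatz, $2i\partial\bar\partial f(y)=(\Theta f')'dy\wedge\theta+\Theta f'd\theta$. The Ricci form of $G_{k,0}$ is that of the base minus $i\partial\bar\partial\log F$, and $\Theta_0(\log F)'=F'/w$ is smooth on $[-1,1]$. So $G_{k,0}$ has bounded Ricci curvature, and in the same way so does $G_0$.

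Let $\chi$ be a product of standard cutoffs in $y_1,y_2$ which vanish within $1/j$ of $\pm1/\sqrt2$ and equal $1$ beyond distance $2/j$. Since $\Theta_0$ has double zeros, the quantities $\Theta_0\chi'^2$, $\Theta_0\chi''$ and $\Theta_0'\chi'$ are bounded independently of $j$. By \eqref{metric}, so are $|\nabla\chi|$ and $|\cD\chi|$. The support $Z_j$ of $\nabla\chi$ has volume tending to zero.

Testing the equation against $\chi^4g$ gives, in $L^2$ norms,
\begin{equation}\label{cacc}
\|\chi^2\cD g\|\le C\,\big\|1+\chi|\nabla g|\big\|_{L^2(Z_j)} .
\end{equation}
Put $f=\chi^2g$. The Bochner formula and \eqref{cacc} give
\[
\|\Delta f\|\le C(\|\cD f\|+\|\nabla f\|)\le C(1+\|\chi\nabla g\|).
\]
Integrating $g\Delta f$ by parts then gives $\|\chi\nabla g\|^2\le C(1+\|\chi\nabla g\|)$. Hence $\nabla g\in L^2$, and the right side of \eqref{cacc} tends to $0$.\fine

We also need the limits of the potentials. For a cell $Q$, subtract from $U_\eps$ its tangent plane at a fixed interior point of $Q$, taking the origin for $Q_0$. The resulting functions $U^Q_\eps\ge0$ converge smoothly in the interior of $Q$ to a function $U^Q$. Since $1/\Theta_0$ and $1/\Xi$ are not integrable at their poles, $\nabla U^Q$ is a diffeomorphism onto $\R^3$.

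Hence the maps $\Phi_{U_\eps^Q}$ converge to a biholomorphism from the part of $X^\circ$ over the interior of $Q$ onto $\cP$. The potentials $\ph_\eps^Q$ given by \eqref{legendre} are uniformly bounded above. They converge locally smoothly on $\cP$ to an $\om$-psh function $\ph^Q$. Its non-pluripolar mass is $|Q|$, where $|\cdot|$ denotes the normalised volume of the preimage in $\tX$.

\medskip
\dimo[ of Theorem \ref{example}(i)] The potentials $\ph_\eps^{Q_0}$ descend to $X$. Normalise them by $E=0$. By \eqref{subslope} and \eqref{almost} their K-energy is at most $C\eps$ times their distance from $0$.

If a cscK metric existed, the K-energy would grow at least linearly in $d_1$, by Lemma \ref{fields} and \cite{BDL2}. The distances would then be bounded. So $\ph^{Q_0}$ would have finite energy, and therefore full mass. But $|Q_0|<1$.\fine

\subsection{Rays of nonpositive slope.}
Let $u$ be a geodesic ray on $\tX$ with $|u_t|\le\Lambda t$ and $\mathcal M_0\{u\}\le0$. We use the notation of (D). By \eqref{weight},
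\begin{equation}\label{positive}
\int\cS_\ph\,g^\ph\MA(\ph)\ge0\qquad\text{for all }\ph\in\cH .
\end{equation}
The next lemma allows us to differentiate this inequality.

\begin{lemma}\label{lipschitz}
If $\om_{\ph'}\ge(1-\delta)\om_\ph$ with $0<\delta<1$, then $g^{\ph'}\ge g^\ph-2\Lambda\delta$.
\end{lemma}
\dimo Write $\ph'=(1-\delta)\ph+\delta\psi$, where $\psi$ is smooth and $\om$-psh. The subgeodesic $(1-\delta)u^\ph_t+\delta(\psi-\Lambda t)$ starts at $\ph'$ and is at most $u_t+O(1)$. So it lies below $u^{\ph'}_t$. Differentiate at $t=0$.\fine

For an affine function $l$, let $\ph$ be the potential of $U_\eps+l$ and put
\[
g_{\eps,l}=g^\ph\circ\Phi_{U_\eps+l}.
\]
These functions on $(\tX,\varpi)$ all have law $\nu_u$. By Lemma \ref{lipschitz} they depend continuously on $l$ in $L^1$. Let $\cG$ be the set of real functions on $X^\circ$ with $\cD g=0$ and law $\nu_u$. Killing potentials form a finite dimensional space, so $\cG$ is compact.

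\begin{lemma}\label{rigid}
As $\eps\to0$, the $L^1$ distance from $g_{\eps,l}$ to $\cG$ tends to $0$, uniformly in $l$.
\end{lemma}
\dimo Let $g_j=g_{\eps_j,l_j}$ with $\eps_j\to0$. Fix a compact $Z\subset X^\circ$ and $r>2n$, with conjugate exponent $r'$. Let $f$ be smooth and supported in $Z$, with $\|f\|_{W^{4,r}}\le1$. In particular $f$ is bounded in $C^3$.

Perturb the K\"ahler form of $G_{\eps_j}$ by $s\,dd^cf$. By Lemma \ref{lipschitz}, $g_j$ changes by $O(|s|)$ uniformly. By \eqref{almost} the new $\cS$ is
\[
O(\eps_j)+sL_jf+O(s^2)(1+|\nabla^4f|),
\]
where $L_j$ is the linearisation. Taking $s=\pm\sqrt{\eps_j}$ in \eqref{positive} gives
\[
\Big|\int g_j\,L_jf\,\varpi^n\Big|\le C_Z\sqrt{\eps_j}.
\]
On $Z$ the coefficients of $L_j$ converge to those of a negative multiple of $\cD^*\cD$. Hence $\cD^*\cD g_j\to0$ in $W^{-4,r'}_{\rm loc}(X^\circ)$.

The $g_j$ are uniformly bounded, so a subsequence converges to some bounded $g$ in $W^{-1,r'}_{\rm loc}$, and $\cD^*\cD g=0$. The interior elliptic estimate upgrades this to convergence in $L^{r'}_{\rm loc}$, hence in $L^1(\tX)$. So $g$ has law $\nu_u$, and $g\in\cG$ by Lemma \ref{liouville}.\fine

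\dimo[ of Theorem \ref{example}(ii)] Take a normal K\"ahler test configuration for $X$ with $\DF_0\le0$, and pull its ray back to $\tX$. We get a $\Gamma$-invariant ray $u=\gamma_D+O(1)$ with $\mathcal M_0\{u\}\le0$. We must show that $\nu_u$ is a point mass.

\medskip\noindent\emph{Step 1: the cells where the velocity is maximal.}
Choose $\eps_j\to0$ with $g_{\eps_j,0}\to g\in\cG$. The limit $g$ is $\Gamma$-invariant, so by Lemma \ref{fields} it is constant over $Q_0$. This constant is an atom of $\nu_u$. By (D) it equals $b=\lambda_{\max}$.

Over any cell, an element of $\cG$ is either constant or has level sets of measure zero. So the cells over which it equals $b$ have total volume exactly $\nu_u\{b\}$. For a set $I$ of cells, let $\cG_I$ consist of those elements which equal $b$ over precisely the cells of $I$. The fixed total volume makes the $\cG_I$ closed. They are therefore finitely many disjoint compact sets.

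Let $I$ be the set with $g\in\cG_I$. It is $\Gamma_1$-invariant and contains $Q_0$. For each $j$ the family $\{g_{\eps_j,l}\}_l$ is connected. By Lemma \ref{rigid}, the whole family approaches $\cG_I$ as $j\to\infty$.

\medskip\noindent\emph{Step 2: convexity.}
Let $Q\in I$ and $\ph_j=\ph^Q_{\eps_j}$. By Step 1, $g^{\ph_j}\to b$ in $L^1_{\rm loc}(\cP)$. By (D) and convexity in $t$,
\[
u_t+\sup\ph_j\ \ge\ u_t^{\ph_j}\ \ge\ \ph_j+t\,g^{\ph_j}.
\]
Letting $j\to\infty$ and taking the infimum over $t$ gives
\begin{equation}\label{below}
\psi_b\ge\ph^Q-C\qquad(Q\in I).
\end{equation}
So $\psi_b$ is less singular than $\log\sum_{Q\in I}e^{\ph^Q}$. This function is again given by a smooth convex function of $\rho$. The closure of its gradient image is the convex hull of $\bigcup I$, and its mass is the volume of this hull.

By \eqref{mass}, the mass of $\psi_b$ is $\nu_u\{b\}=|\bigcup I|$. Monotonicity of the mass shows that $\bigcup I$ is convex. Each slice $x_3=\text{const}$ is a $3\times3$ grid, and $\Gamma_1$ is transitive on the side cells and on the corner cells. Hence either $I=\{Q_0\}$ or $I$ contains every cell. In the second case $\nu_u$ is a point mass.

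\medskip\noindent\emph{Step 3: irrationality.}
Suppose $I=\{Q_0\}$. Then $\psi_b$ and $\ph^{Q_0}$ have the same positive mass. By \eqref{below} and (D), they have the same Lelong number along every divisor over $\tX$.

Each nonzero $\xi\in\Z^3$ defines a fibrewise toric divisorial valuation $v_\xi$ on $\tX$, corresponding to $\rho\to\infty$ in the direction $\xi$. By \eqref{legendre}, $v_\xi(\ph^{Q_0})$ is a fixed positive multiple of $h_P(\xi)-h_{Q_0}(\xi)$, where $h$ denotes the support function.

On the other hand $u_t-bt$ decreases to $\psi_b$, and $u=\gamma_D+O(1)$. So, up to a bounded term, $\psi_b$ is the restriction of $\gamma_{D-b\cX_0}$ to the strict transform of $\tX\times\{0\}$. It thus has the singularities of an $\R$-divisor on a modification of the projective manifold $\tX$. Consequently $v_\xi(\psi_b)$ is a finite real linear combination of functions $\xi\mapsto v_\xi(\mathfrak b)$, for ideal sheaves $\mathfrak b$ on $\tX$.

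On each maximal cone of the fan of $Y$, such a function is a minimum of finitely many integral linear forms. To see this, expand generators of $\mathfrak b$ in the fibre coordinates of the corresponding chart.

It follows that $h_{Q_0}$ is linear on the cones of a rational fan, so every facet of $Q_0$ has a rational normal direction. But $Q_0$ has a facet with normal $(\sqrt2,0,-1)$. This contradiction completes the proof.\fine

\end{document}
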